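\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sch}{\mathcal S}
\newcommand{\z}{\mathbf z}
\newcommand{\Mz}{\mathcal M_{\mathbf z}}
\newcommand{\bXi}{\boldsymbol\Xi}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp orbital stability in the endpoint case]{Sharp orbital stability of algebraic solitons and multi-solitons of the derivative nonlinear Schr\"odinger equation}
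\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the derivative nonlinear Schr\"odinger equation
\[
iq_t+q_{xx}+i\partial_x\bigl(|q|^2q\bigr)=0,\quad (t,x)\in\R\times\R .
\]
We show that the endpoint, or algebraic, solitary wave is orbitally stable in $H^s(\R)$ for every $s\ge0$, including the critical space $L^2(\R)$. A solution that starts within $\delta$ of the orbit stays within $C\delta^{1/4}$ of it. The exponent $1/4$ is optimal, even for Schwartz data and even if the frequency and speed are modulated. Both statements hold for all multi-solitons with distinct spectral parameters that contain an algebraic soliton. For those that contain none, we obtain the bound $C\delta$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stability of solitons of the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{dnls}
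iq_t+q_{xx}+i\partial_x\bigl(|q|^2q\bigr)=0,\quad (t,x)\in\R\times\R .
\end{equation}
The mass $M(q)=\|q\|_{L^2}^2$ is conserved. It is also invariant under the scaling $q\mapsto h^{1/2}q(h^2t,hx)$, so $L^2(\R)$ is the critical space.

The Cauchy problem is now well understood. Global $H^1$ solutions were constructed by Hayashi and Ozawa \cite{HO} for mass below $2\pi$, and by Wu \cite{Wu} for mass below $4\pi$. Bahouri and Perelman \cite{BP} treated all data in $H^{1/2}(\R)$. Harrop-Griffiths, Killip, Ntekoume, and Vi\c san \cite{HGKNV} then proved global well-posedness in $H^s(\R)$ for all $s\geq0$.

Solitary waves $e^{i\omega t}Q(x-ct)$ exist when $c^2<4\omega$ and at the endpoint $c=2\sqrt\omega>0$. We label them by a spectral parameter
\[
z=|z|e^{i\varphi}\in\mathcal Z:=\C^+\cup(-\infty,0),\qquad 0<\varphi\le\pi,\qquad \omega=4|z|^2,\quad c=-4\re z,
\]
where $\C^+$ is the open upper half-plane. Put $w_z(x)=\cosh(2x\im z)+i\tan(\varphi/2)\sinh(2x\im z)$ for $z\in\C^+$. For $z<0$ we use the limit $w_z(x)=1+4i|z|x$. The profile is
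\begin{equation}\label{profile}
Q_z=-\bar G_zS_z,\qquad G_z=\frac{w_z}{\bar w_z},\qquad S_z=\frac{4\sqrt{|z|}\sin(\varphi/2)\,e^{-2ix\re z}}{w_z}.
\end{equation}
It decays exponentially if $z\in\C^+$. The endpoint corresponds to $z<0$, and gives the algebraic soliton
\[
Q_{-\rho}(x)=-4\sqrt\rho\,e^{2i\rho x}\frac{1-4i\rho x}{(1+4i\rho x)^2},\qquad \rho=c/4 .
\]

Let $\z=(z_1,\dots,z_N)\in\mathcal Z^N$ have distinct entries. The $N$-fold Darboux transformation of the zero solution gives a family $\Mz$ of $N$-soliton profiles, parametrized by $N$ positions and $N$ phases (Definition \ref{d:multi}). For $N=1$ this family is the orbit $\{e^{i\gamma}Q_{z_1}(\cdot-y):\gamma,y\in\R\}$.

\begin{defn}[Orbital stability with exponent $\alpha$]
A set $\mathcal M\subset H^s(\R)$ is orbitally stable in $H^s(\R)$ with exponent $\alpha>0$ if there are $C,\delta_0>0$ with the following property. For $0<\delta\le\delta_0$, every solution of \eqref{dnls} with $\dist_{H^s}(q(0),\mathcal M)<\delta$ satisfies
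\[
\sup_{t\in\R}\dist_{H^s}(q(t),\mathcal M)\le C\delta^\alpha .
\]
\end{defn}

Away from the endpoint, $H^1$ stability of one soliton is due to Guo and Wu \cite{GW} and to Colin and Ohta \cite{CO}. Sums of widely separated solitons were treated in $H^1$, under conditions on the parameters, by Miao, Tang, and Xu \cite{MTX} and by Le Coz and Wu \cite{LW}. Yang, Fan, and Liu \cite{YFL} proved a Lipschitz stability estimate in $L^2$ for one non-endpoint soliton, following the B\"acklund method of Mizumachi and Pelinovsky \cite{MP}. Low-regularity stability of whole multi-soliton families is known for the cubic NLS \cite{CP,KT} and for KdV \cite{KV}.

At the endpoint, the eigenvalue of the Lax operator is embedded in the continuous spectrum. Klaus, Pelinovsky, and Rothos \cite{KPR} studied how it bifurcates under perturbation. Kwon and Wu \cite{KW} proved a conditional stability result modulo scaling. Recently Shen, Wu, and Yang \cite{SWY} proved unconditional orbital stability in $H^1(\R)$, and this is the starting point of the present paper. Their proof is by compactness and gives no rate. It also uses the conserved energy, which is not available in $L^2$.

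Our results are as follows.

\begin{thm}\label{t:main}
Let $s\geq0$, and let $z_1,\dots,z_N\in\mathcal Z$ be distinct. Then $\Mz$ is orbitally stable in $H^s(\R)$ with exponent
\[
\alpha=\begin{cases}1/4&\text{if some $z_j$ is negative},\\ 1&\text{if all $z_j$ lie in $\C^+$}.\end{cases}
\]
In particular, the solitary wave with $c>0$ and $c^2=4\omega$ is orbitally stable in $H^s(\R)$ with exponent $1/4$.
\end{thm}

\begin{thm}\label{t:sharp}
Let $s$ and $\z$ be as in Theorem \ref{t:main}, with some $z_j$ negative. There are $c_*,d_0>0$ such that for every small $\delta>0$ there are a Schwartz solution $q$ of \eqref{dnls} and a time $t_*$ with
\[
\dist_{H^s}(q(0),\Mz)<\delta,\qquad \dist_{L^2}(q(t_*),\mathcal M_{\z'})\ge c_*\delta^{1/4}.
\]
The second inequality holds for all $\z'\in\mathcal Z^N$ with $\max_j|z_j'-z_j|\le d_0$.
\end{thm}

\begin{remark}
The case $N=1$, $s=1$ of Theorem \ref{t:main} contains the main theorem of \cite{SWY}. The range $s\ge0$ is the full range in which the flow is known to be well-posed. Theorem \ref{t:sharp} shows that the Lipschitz estimate of \cite{YFL} fails at the endpoint, even though that estimate allows the spectral parameter to move.
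\end{remark}

\begin{remark}
We assume nothing about the positions, phases, or speeds of the solitons, and the constants depend only on $s$ and $\z$. We do not treat higher-order solitons, for which some of the $z_j$ coincide. Lemma \ref{l:super} needs distinct parameters.
\end{remark}

\subsection{Outline of the proofs}

As in \cite{MP,YFL,SWY}, we remove the solitons by B\"acklund transformations, evolve the small remainder $r$, and put the solitons back. We use the variables $(G,S)$ of \cite{PSS,HGKV}, and the phase equation for $G$ and the centering used in \cite{SWY}.

First we locate the eigenvalues. An integral identity shows that eigenfunctions remain uniformly localized as the eigenvalue approaches the negative axis. It follows that a perturbation of size $\delta$ moves an embedded eigenvalue by $O(\delta^{1/2})$. The mass shift then gives $M(r)\lesssim\delta^{1/2}$, which explains the exponent $1/4$.

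Next we replace the compactness argument of \cite{SWY} by an estimate that needs only $\|r\|_{L^2}\le\eta$. Hardy's inequality controls the region $|x|\lesssim\eta^{-2}$, and almost monotonicity of the phase controls the tails. The multi-soliton case reduces to this estimate, because the nonlinear superposition formula remains smooth up to the endpoint.

For Theorem \ref{t:sharp}, we move the embedded eigenvalue a distance comparable to $\delta^{1/2}$ into $\C^+$. The remainder then has mass comparable to $\delta^{1/2}$ and is concentrated at a positive frequency. An interaction Morawetz identity forces it to spread out, and at that time no multi-soliton can account for its mass.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects known facts and constructs $\Mz$. Section \ref{s:spec} contains the eigenvalue bounds and the inverse B\"acklund estimate. Theorems \ref{t:main} and \ref{t:sharp} are proved in Sections \ref{s:main} and \ref{s:sharp}.

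\section{Preliminaries}\label{s:prelim}

Fix $\z$ and $s$. Implicit constants depend only on these. We write $\langle x\rangle=(1+x^2)^{1/2}$, and primes on functions of $x$ denote derivatives.

Choose $d_0>0$ so that the discs $|k-z_j|\le d_0$ are disjoint, avoid $[0,\infty)$, and avoid $\R$ when $z_j\in\C^+$. Set
\[
\Omega_j=\{k\in\C^+:|k-z_j|<d_0\},\qquad P(k)=\prod_{j=1}^N(1-k/z_j)(1-k/\bar z_j).
\]
Let $\nu_j=2$ if $z_j<0$, and $\nu_j=1$ otherwise. Then
\begin{equation}\label{Psize}
|P(k)|\sim|k-z_j|^{\nu_j}\quad\text{on }\overline{\Omega_j}.
\end{equation}

\subsection{The perturbation determinant}
The Kaup--Newell spectral problem \cite{KN} is
\begin{equation}\label{KN}
\psi'=U(f)\psi,\qquad U(f)=\begin{pmatrix}-ik&\lambda f\\-\lambda\bar f&ik\end{pmatrix},\qquad k=\lambda^2 .
\end{equation}
For $k\in\C^+$ we take $\lambda$ in the first quadrant. For $f\in L^2$, define
\[
a(k;f)=\det\bigl[1-k(-ik-\partial_x)^{-1}f(-ik+\partial_x)^{-1}\bar f\,\bigr].
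\]
We also need
\[
\cH_1(f)=\int\im(\bar ff')+\tfrac12|f|^4\,dx,\qquad
\cH_2(f)=\int|f'|^2+\tfrac32|f|^2\im(\bar ff')+\tfrac12|f|^6\,dx .
\]
The following facts are taken from \cite{HGKV,BP}; see also \cite[Section 2]{SWY}.

\begin{lem}\label{l:det}
\begin{enumerate}
\item[(i)] For $f\in L^2$, the function $a(\cdot;f)$ is holomorphic on $\C^+$, and $a(i\kappa;f)\to1$ as $\kappa\downarrow0$. It vanishes at $k$ if and only if \eqref{KN} has a nonzero solution in $H^1$. This eigenfunction is unique up to a constant factor and never vanishes.
\item[(ii)] The operator subtracted from $1$ in the determinant is a bounded bilinear function of $(f,\bar f)\in L^2\times L^2$ with values in the trace class, locally uniformly in $k\in\C^+$. Hence $f\mapsto a(k;f)$ is smooth, and each derivative is bounded on bounded sets, locally uniformly in $k$.
\item[(iii)] For $f\in\Sch$, $a$ is the reciprocal transmission coefficient of \eqref{KN}. It extends continuously to $\overline{\C^+}\times\Sch$, and $|a(k;f)|\ge1$ for $k<0$. As $k\to i\infty$,
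\begin{equation}\label{expansion}
\log a(k;f)=-\tfrac i2M(f)+\tfrac i{4k}\cH_1(f)-\tfrac i{8k^2}\cH_2(f)+O(|k|^{-3}).
\end{equation}
\item[(iv)] Schwartz solutions of \eqref{dnls} conserve $a(k;\cdot)$, $M$, $\cH_1$, and $\cH_2$.
\end{enumerate}
\end{lem}

\subsection{The B\"acklund transformation}

\begin{defn}
Let $z=|z|e^{i\varphi}\in\mathcal Z$ and $r\in\Sch$. A \emph{triple over $r$} is a triple $\Xi=(G,S,z)$ in which $G=e^{i\theta}$ and $S$ are smooth functions of $x$ with $|\theta|\le\varphi$, $\theta(\pm\infty)=\pm\varphi$, and
\begin{align}
|S|^2&=8|z|(\cos\theta-\cos\varphi),\label{Ta}\\
\theta'&=\tfrac12|S|^2-\re(\bar Gr\bar S),\label{Tb}\\
S'&=-2i|z|\bigl(\bar GS+(1-\bar G^2)r\bigr).\label{Tc}
\end{align}
\end{defn}

For all $y,\gamma\in\R$, the functions in \eqref{profile} give a triple over $0$:
\begin{equation}\label{pure}
\Xi_{z,y,\gamma}=\bigl(G_z(\cdot-y),\,e^{i\gamma}S_z(\cdot-y),\,z\bigr).
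\end{equation}

Now let $f\in\Sch$, let $z\in\C^+$ be a zero of $a(\cdot;f)$, and let $\psi$ be the eigenfunction at $\lambda=\sqrt z$. Set
\[
d=\lambda|\psi_1|^2+\bar\lambda|\psi_2|^2,\quad G=\frac{\bar d}d,\quad S=\frac{4\im z\,\psi_1\bar\psi_2}{d},\quad \mathbf B_zf=G^2f+GS .
\]
The next lemma is known from \cite{PSS,HGKV}; we quote it from \cite[Lemmas 2.4 and 2.5]{SWY}. As in \cite{SWY}, the shifts of $\cH_1$ and $\cH_2$ are obtained by inserting \eqref{ashift} into \eqref{expansion}.

\begin{lem}\label{l:back}
The function $r=\mathbf B_zf$ is Schwartz, $(G,S,z)$ is a triple over $r$, and $|f|^2-|r|^2=2\theta'$. Moreover,
\begin{gather}
a(k;r)=\frac{1-k/\bar z}{1-k/z}\,a(k;f),\label{ashift}\\
(M,\cH_1,\cH_2)(f)-(M,\cH_1,\cH_2)(r)=\bigl(4\arg z,\,-8\im z,\,8\im(z^2)\bigr).\label{shift}
\end{gather}
If $q(t)$ is a Schwartz solution of \eqref{dnls} and $a(z;q(0))=0$, then $\mathbf B_zq(t)$ is also a Schwartz solution.
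\end{lem}

\subsection{Superposition and multi-solitons}
Iterated Darboux transformations for DNLS are classical \cite{Imai,XHW}. We need a version that is visibly regular at the endpoint, and we derive it using noncommutative polynomials \cite{Ore}.

For polynomials $A,B$ in $k$, write $A^\#(k)=\overline{A(\bar k)}$ and
\[
[A,B]=\begin{pmatrix}A&\lambda B\\-\lambda B^\#&A^\#\end{pmatrix}.
\]
These matrices form a ring $\mathcal R$. It contains $U(f)=[-ik,f]$, and it contains the adjugate $D^*=[A^\#,-B]$ of each element $D=[A,B]$.

Put $\Lambda=[0,1]$ and identify $c\in\C$ with $[c,0]$. Then $\Lambda c=\bar c\Lambda$ and $\Lambda^2=-k$, and each $D\in\mathcal R$ is uniquely a finite sum $\sum c_n\Lambda^n$. The degree in $\Lambda$ is additive. For $D\neq0$, every $E\in\mathcal R$ is uniquely $TD+R$ with $\deg R<\deg D$. Finally, $\det D=AA^\#+kBB^\#$ is a real polynomial in $k$ of degree $\deg D$.

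We say that $D(x)=[A,B]$ \emph{maps $r$ to $f$} if $D'=U(f)D-DU(r)$, that is,
\begin{equation}\label{inter}
A'=k(\bar rB-fB^\#),\qquad B'=-2ikB+fA^\#-rA .
\end{equation}
In that case $D^*$ maps $f$ to $r$. Such maps compose under multiplication. Suppose $\deg D=2N$, and let $A_N$ and $B_{N-1}$ be the coefficients of $k^N$ in $A$ and of $k^{N-1}$ in $B$. The coefficient of $k^N$ in the second equation gives
\begin{equation}\label{formula}
f=\cG r+\cF,\qquad \cG=A_N/\bar A_N,\qquad \cF=2iB_{N-1}/\bar A_N .
\end{equation}

For $\Xi=(G,S,z)$, define
\[
D_\Xi=\Bigl[1-\frac{\bar Gk}{|z|},\,-\frac{iS}{2|z|}\Bigr].
\]
Let $\Xi$ be a triple over $r$. Substitution of \eqref{Ta}--\eqref{Tc} shows that $\det D_\Xi=(1-k/z)(1-k/\bar z)$ and that $D_\Xi$ maps $r$ to $\bar G^2r-\bar GS$. For the triple in Lemma \ref{l:back}, substitution also gives $D_\Xi^*\psi=0$ at $\lambda=\sqrt z$.

Let $K\subset\C^{3N}$ be the compact set of all $\bXi=(\Xi_j)_{j=1}^N$, $\Xi_j=(G_j,S_j,\zeta_j)$, such that
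\[
\zeta_j\in\overline{\Omega_j},\qquad |G_j|=1,\qquad |S_j|^2=8(|\zeta_j|\re G_j-\re\zeta_j).
\]

\begin{lem}[Superposition]\label{l:super}
For $\bXi$ in a neighborhood of $K$, there is a unique $D(\bXi)\in\mathcal R$ of degree $2N$ and constant term $1$ that is a left multiple of every $D_{\Xi_j}$. It depends smoothly on $\bXi$, and $\det D(\bXi)=\prod_j\det D_{\Xi_j}$.

Suppose that $\bXi(x)\in K$ consists of triples over the same $r$. Then $D(\bXi)$ maps $r$ to $\cG(\bXi)r+\cF(\bXi)$, with $\cG$ and $\cF$ as in \eqref{formula}.
\end{lem}

\begin{proof}
On $K$, and hence near $K$, the polynomials $\det D_{\Xi_j}$ are quadratic, pairwise coprime, and equal to $1$ at $k=0$. So the determinant of a common left multiple is divisible by their product. In particular, a nonzero common left multiple has degree at least $2N$.

Consider the real-linear map that sends $\Lambda E$, with $\deg E<2N$, to its $N$ remainders modulo the $D_{\Xi_j}$. The domain and the target both have real dimension $4N$. If $\Lambda E$ is in the kernel, then the product above divides $\det(\Lambda E)=k\det E$, hence divides $\det E$. This forces $E=0$. So the map is bijective, and exactly one $D=1+\Lambda E$ is a common left multiple. The degree and determinant of $D$ follow, and Cramer's rule gives smoothness. By division with remainder, every common left multiple is a left multiple of $D$.

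Now let $D_{\Xi_j}$ map $r$ to $f_j$, and write $D=E_jD_{\Xi_j}$. Then
\[
D'+DU(r)=\bigl(E_j'+E_jU(f_j)\bigr)D_{\Xi_j}\quad\text{for every }j.
\]
Hence $D'+DU(r)=VD$ with $\deg V\le2$. Comparing the constant terms and the leading terms gives $V=[-ik,f]=U(f)$ for some $f$. Then \eqref{formula} identifies $f$.
\end{proof}

The map $[A,B]\mapsto[A,-B]$ is an automorphism of $\mathcal R$. So $\cG$ is even and $\cF$ is odd in $(S_1,\dots,S_N)$. Using an even cutoff, we extend both from $K$ to functions in $C_c^\infty(\C^{3N})$ with the same parities. Taylor's formula then gives smooth functions $F_j,\widetilde F_j$ such that
\begin{equation}\label{Fform}
\cF(\bXi)=\sum_j\bigl(F_j(\bXi)S_j+\widetilde F_j(\bXi)\bar S_j\bigr).
\end{equation}

\begin{defn}[Multi-solitons]\label{d:multi}
$\Mz$ is the set of functions $Q=\cF(\bXi)$ with $\Xi_j=\Xi_{z_j,y_j,\gamma_j}$ and $y_j,\gamma_j\in\R$. We write $D_Q=D(\bXi)$.
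\end{defn}

The matrix $D_Q$ maps $0$ to $Q$, and $\det D_Q=P$. Its coefficients and their $x$-derivatives are bounded, uniformly in $Q$.

We have $|w_z(x)|\gtrsim\langle x\rangle$ for $z\in\bigcup_j\overline{\Omega_j}$. So \eqref{Fform}, \eqref{Tb}, and \eqref{Tc} give
\begin{equation}\label{decay}
|\partial_x^nQ(x)|\lesssim_n\sum_j\langle x-y_j\rangle^{-1},
\end{equation}
uniformly for $Q\in\mathcal M_{\z'}$ and $\z'\in\prod_j\overline{\Omega_j}$. By dominated convergence, $Q$ depends continuously on $\z'$ in $H^1$ when the $y_j$ and $\gamma_j$ are fixed. If all $z_j'$ lie in $\C^+$, then $Q\in\Sch$.

\begin{lem}[Removal]\label{l:remove}
Let $f\in\Sch$, let $\zeta_j\in\Omega_j$ be zeros of $a(\cdot;f)$, and set $r=\mathbf B_{\zeta_N}\cdots\mathbf B_{\zeta_1}f$. Then there are triples $\Xi_j=(G_j,S_j,\zeta_j)$ over $r$ such that, with $\cG=\cG(\bXi(x))$ and $\cF=\cF(\bXi(x))$,
\begin{equation}\label{removed}
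f=\cG r+\cF,\qquad |\cG|=1,\qquad |f|^2-|r|^2=i\bar\cG\,\partial_x\cG .
\end{equation}
If $f\in\mathcal M_{(\zeta_1,\dots,\zeta_N)}$, then $a(k;f)=\prod_j\frac{1-k/\zeta_j}{1-k/\bar\zeta_j}$ and $r=0$.
\end{lem}

\begin{proof}
By \eqref{ashift}, the zeros can be removed in any order. Fix an order, and let $D$ be the product of the $N$ matrices $D_\Xi$ from the successive steps. Then $D$ maps the final potential to $f$, and it has degree $2N$ and constant term $1$.

Let $\psi^j$ be the eigenfunction of $f$ at $\zeta_j$. The adjugate of each step sends $L^2$ solutions of \eqref{KN} to $L^2$ solutions for the next potential. At the step that removes $\zeta_j$, it annihilates the eigenfunction. Therefore
\begin{equation}\label{kernel}
D^*\psi^j=0\quad\text{at }\lambda=\sqrt{\zeta_j},\qquad j=1,\dots,N.
\end{equation}

These conditions determine $D$. Indeed, the adjugates of two solutions differ by $\Lambda E$ with $\deg E<2N$, and $\det E$ vanishes at the $2N$ points $\zeta_j,\bar\zeta_j$. So $D$ does not depend on the order, and by \eqref{formula} neither does $r$.

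Removing $\zeta_j$ last exhibits a right factor $D_{\Xi_j}$ of $D$, where $\Xi_j$ is a triple over $r$. Thus $D=D(\bXi)$. Also $\cG$ is the product of the factors $e^{-2i\theta}$ from the successive steps. Adding the density identities of Lemma \ref{l:back} proves \eqref{removed}.

Finally, let $f=Q\in\mathcal M_{(\zeta_1,\dots,\zeta_N)}$. Then $D_Q\,\mathrm{diag}(e^{-ikx},e^{ikx})$ solves \eqref{KN}, and
\[
D_Q(-\infty)=\Bigl[\prod_j(1-k/\bar\zeta_j),0\Bigr],\qquad D_Q(+\infty)=\Bigl[\prod_j(1-k/\zeta_j),0\Bigr].
\]
This gives the formula for $a$. At $k=\zeta_j$, the first column of this solution is nonzero and decays at $-\infty$, so it is a multiple of $\psi^j$. Since $D_Q^*D_Q=\det D_Q$ vanishes there, $D_Q$ satisfies \eqref{kernel}. Hence $D=D_Q$ and $r=0$.
\end{proof}

By \eqref{shift}, and by continuity in $\z$ when some $z_j$ is negative, every $Q\in\Mz$ satisfies
\begin{equation}\label{values}
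(M,\cH_1,\cH_2)(Q)=\sum_j\bigl(4\arg z_j,\,-8\im z_j,\,8\im(z_j^2)\bigr).
\end{equation}

\subsection{Well-posedness}

\begin{prop}\label{p:wp}
Let $s\geq0$. Equation \eqref{dnls} is globally well-posed in $H^s(\R)$, with continuous dependence on the data, and Schwartz data give Schwartz solutions \cite{HGKNV}. If $q$ is a Schwartz solution with $\|q(0)\|_{H^s}\le R$, then $\sup_t\|q(t)\|_{H^s}\le C(s,R)$. This bound is proved in \cite{HGKV} for $0<s<\frac12$ and in \cite{BLP} for $s\ge\frac12$.
\end{prop}

When $s>0$, we may rescale a nonzero solution so that $\|q(0)\|_{\dot H^s}=1$ without changing its mass. Applying the bound and undoing the scaling, we find that Schwartz solutions satisfy
\begin{equation}\label{linear}
\sup_t\|q(t)\|_{H^s}\lesssim\|q(0)\|_{H^s}\qquad\text{if }M(q(0))\le1 .
\end{equation}

\section{Spectral analysis}\label{s:spec}

\subsection{Location of the zeros}
The point of the next lemma is that the constant does not degenerate as $\im k\to0$.

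\begin{lem}\label{l:loc}
Let $Q\in\Mz$ and $\|f-Q\|_{L^2}\le1$. If $k\in\C^+\cap\overline{\Omega_j}$ and $a(k;f)=0$, then
\[
|k-z_j|^{\nu_j}\lesssim\bigl\||D_Q(\cdot,\lambda)|\,(f-Q)\bigr\|_{L^2}\lesssim\|f-Q\|_{L^2}.
\]
\end{lem}

\begin{proof}
Let $\psi$ be the eigenfunction. By \eqref{KN},
\[
\bigl(|\psi_1|^2-|\psi_2|^2\bigr)'=2\im k\,|\psi|^2+4\re\lambda\,\re(f\bar\psi_1\psi_2).
\]
We integrate over $\R$ and use $\im k=2\re\lambda\im\lambda$ to cancel the factor $\re\lambda>0$. This gives
\[
\im\lambda\,\|\psi\|_{L^2}^2=-\int\re(f\bar\psi_1\psi_2)\,dx\le\|f\|_{L^2}\|\psi\|_{L^\infty}\|\psi\|_{L^2}.
\]
Since $\im\lambda\gtrsim1$ on $\overline{\Omega_j}$, we get
\begin{equation}\label{localized}
\|\psi\|_{L^2}\lesssim\|\psi\|_{L^\infty}.
\end{equation}

The function $\chi=D_Q^*\psi$ tends to zero at $\pm\infty$ and solves
\[
\chi'=U(0)\chi+g,\qquad g=D_Q^*\bigl(U(f)-U(Q)\bigr)\psi .
\]
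Integrate the first component from $+\infty$ and the second from $-\infty$. The resulting kernels have modulus at most one, so $\|\chi\|_{L^\infty}\lesssim\|g\|_{L^1}$. Since $P(k)\psi=D_Q\chi$, it follows that
\[
|P(k)|\,\|\psi\|_{L^\infty}\lesssim\bigl\||D_Q|(f-Q)\bigr\|_{L^2}\|\psi\|_{L^2}.
\]
Now apply \eqref{localized} and \eqref{Psize}.
\end{proof}

\begin{prop}\label{p:zeros}
Let $Q\in\Mz$, $f\in\Sch$, and $\|f-Q\|_{L^2}\le\delta$, where $\delta>0$ is small. Then $a(\cdot;f)$ has exactly one zero $\zeta_j$ in each $\Omega_j$. With $r=\mathbf B_{\zeta_N}\cdots\mathbf B_{\zeta_1}f$ and $\alpha$ as in Theorem \ref{t:main},
\[
|\zeta_j-z_j|\lesssim\delta^{1/\nu_j},\qquad \|r\|_{L^2}\lesssim\delta^\alpha .
\]
\end{prop}

\begin{proof}
Choose $z_j^\sharp\in\Omega_j$ so close to $z_j$ that some $Q^\sharp\in\mathcal M_{\z^\sharp}\subset\Sch$ lies within $\delta$ of $Q$ in $L^2$. Let $g$ run over the segment from $Q^\sharp$ to $f$. By Lemma \ref{l:loc}, $a(\cdot;g)$ has no zero on $\partial\Omega_j\cap\C^+$. By Lemma \ref{l:det}(iii), it has none on $\partial\Omega_j\cap\R$. So the number of zeros in $\Omega_j$ is constant along the segment, by the argument principle. Lemma \ref{l:remove} shows that this number is one for $Q^\sharp$. The bound on $\zeta_j$ follows from Lemma \ref{l:loc}.

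By \eqref{shift} and \eqref{values},
\begin{equation}\label{massr}
M(r)=M(f)-M(Q)-4\sum_j(\arg\zeta_j-\arg z_j).
\end{equation}
This is $O(\delta^{1/2})$, which settles the case $\alpha=1/4$.

Now suppose that all $z_j$ lie in $\C^+$. For $g\in L^2$ near $Q$, set
\[
\mathcal E(g)=M(g)-4\sum_j\im\frac1{2\pi i}\oint_{\partial\Omega_j}\log k\,\frac{\partial_ka(k;g)}{a(k;g)}\,dk .
\]
The function $a(\cdot;Q)$ is the same for all $Q\in\Mz$ and does not vanish on the contours. By Lemma \ref{l:det}(ii), $\mathcal E$ is therefore $C^2$ on a ball around $Q$, with radius and bounds independent of $Q$. For Schwartz $g$, $\mathcal E(g)$ is the mass of the transformed potential. So $\mathcal E\ge0$ on the ball by density, and $\mathcal E(Q)=0$. Thus $Q$ is a critical point, and Taylor's formula gives $M(r)=\mathcal E(f)\lesssim\delta^2$.
\end{proof}

\subsection{The inverse B\"acklund estimate}

\begin{prop}\label{p:inv}
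Let $(G,S,\zeta)$ be a triple over $r\in\Sch$, with $\zeta\in\Omega_j$. Suppose that $\|r\|_{L^2}\le\eta$ and $|\zeta-z_j|\le\eta^{\nu_j}$, where $\eta>0$ is small. Then there are $y,\gamma\in\R$ such that $(G_*,S_*,z_j)=\Xi_{z_j,y,\gamma}$ satisfies
\[
\|G-G_*\|_{L^\infty}+\|S-S_*\|_{L^2}\lesssim\eta .
\]
\end{prop}

\begin{proof}
Write $G=e^{i\theta}$, $G_*=e^{i\theta_*}$, and $\varphi=\arg\zeta$. After a translation and a phase rotation of $(S,r)$, we may assume that $\theta(0)=0$ and $S(0)>0$. We then take $y=\gamma=0$. The system \eqref{Ta}--\eqref{Tc} is invariant under $(\theta,S,r)(x)\mapsto(-\theta,\bar S,\bar r)(-x)$, so it suffices to consider $x\ge0$.

By \eqref{Tb},
\begin{equation}\label{mono0}
\theta'\ge\tfrac14|S|^2-|r|^2 .
\end{equation}
Therefore
\begin{equation}\label{mono}
\theta(x_2)-\theta(x_1)\ge\frac14\int_{x_1}^{x_2}|S|^2\,dx-\eta^2\qquad\text{for }x_1<x_2 .
\end{equation}
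In particular $\|S\|_{L^2}\lesssim1$. Also $\|S\|_{L^\infty}\lesssim1$ by \eqref{Ta}.

\emph{Case 1: $z_j\in\C^+$.} Put $\vartheta=\theta-\theta_*$ and $\Sigma=S-S_*$. Then $\vartheta(0)=0$ and $|\Sigma(0)|\lesssim\eta$, and
\begin{align*}
\vartheta'&=4|z_j|(\cos\theta-\cos\theta_*)+O(\eta+|r|),\\
\Sigma'&=-2i|z_j|\bar G\Sigma+O\bigl(|\vartheta||S_*|+\eta|S|+|r|\bigr).
\end{align*}
Gronwall's inequality gives $|\vartheta|+|\Sigma|\lesssim\eta$ on $[0,1]$.

For $x\ge1$, both $\theta$ and $\theta_*$ stay in a fixed compact subinterval of $(0,\pi)$, by \eqref{mono} and $\theta\le\varphi$. Hence $|\vartheta|'\le-c|\vartheta|+C(\eta+|r|)$ there, and so $|\vartheta|\lesssim\eta$. Since $\re(-i\bar G)=-\sin\theta$, we also get
\[
|\Sigma|'\le-c|\Sigma|+C\bigl(\eta|S_*|+\eta|S|+|r|\bigr).
\]
Young's inequality gives $\|\Sigma\|_{L^2(1,\infty)}\lesssim\eta$.

\emph{Case 2: $z_j=-\rho<0$.} Here $\theta_*=2\arctan(4\rho x)$ and $S_*=4\sqrt\rho\,e^{2i\rho x}/(1+4i\rho x)$. The hypothesis gives $\bigl||\zeta|-\rho\bigr|+(\pi-\varphi)\lesssim\eta^2$. Put $X=\tan(\theta/2)$. By \eqref{Ta},
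\begin{equation}\label{SX}
\langle X\rangle^2|S|^2=16|\zeta|\bigl(\sin^2\tfrac\varphi2-X^2\cos^2\tfrac\varphi2\bigr)=16\rho+O(\eta^2+\eta^4X^2).
\end{equation}
The middle expression shows that $|S|\lesssim\langle X\rangle^{-1}$. So \eqref{Tb} becomes
\begin{equation}\label{Xeq}
X'=4\rho+O\bigl(\eta^2+\eta^4X^2+\langle X\rangle|r|\bigr),\qquad X(0)=0 .
\end{equation}

Let $c_0$ be a small constant, and take $\eta^2\le c_0$. Set
\[
R=c_0\eta^{-2},\qquad e(x)=\eta^2\langle x\rangle+\int_0^x|r| .
\]
Then $e\lesssim\sqrt{c_0}$ on $[0,R]$. As long as $x\le R$ and $|X-4\rho x|\le\langle x\rangle$, integration of \eqref{Xeq} gives
\begin{equation}\label{Xest}
|X-4\rho x|\lesssim\langle x\rangle e(x).
\end{equation}
We fix $c_0$ small enough for this to improve the assumed bound. By continuity, \eqref{Xest} then holds on all of $[0,R]$. Together with \eqref{SX}, it yields
\[
|\theta-\theta_*|\lesssim e/\langle x\rangle,\qquad |S|=|S_*|\bigl(1+O(e)\bigr)\qquad\text{on }[0,R].
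\]

On this interval $|1-\bar G^2|=2|\sin\theta|\lesssim\langle X\rangle^{-1}\lesssim|S|$. Hence \eqref{Ta}--\eqref{Tc} give
\begin{align*}
(\arg S+\theta/2)'&=-2|\zeta|\cos\theta+2|\zeta|(\cos\theta-\cos\varphi)+O(|r|)\\
&=2\rho+O(\eta^2+|r|).
\end{align*}
Since $\arg S_*+\theta_*/2=2\rho x$, we obtain $|\arg S-\arg S_*|\lesssim e$. Altogether,
\[
|\theta-\theta_*|+|S-S_*|\lesssim\eta^2+\frac1{\langle x\rangle}\int_0^x|r|\qquad\text{on }[0,R].
\]
The right side is $O(\eta)$ in $L^\infty(0,R)$ by Cauchy--Schwarz, and it is $O(\eta)$ in $L^2(0,R)$ by Hardy's inequality.

Finally, \eqref{Xest} gives $\pi-\theta(R)\lesssim R^{-1}\lesssim\eta^2$. Since $\theta\le\pi$, \eqref{mono} implies
\[
\sup_{x\ge R}(\pi-\theta)+\int_R^\infty|S|^2\,dx\lesssim\eta^2 .
\]
The same bound holds for $(\theta_*,S_*)$, which completes the proof.
\end{proof}

\subsection{Higher regularity}
For $\sigma\ge0$, let $Z^\sigma$ be the space with norm $\|g\|_{L^\infty}+\|g'\|_{H^\sigma}$. It contains $H^{\sigma+1}$ and the constants. Splitting $g$ into low and high frequencies gives the standard bound
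\begin{equation}\label{prod}
\|gh\|_{H^\tau}\lesssim\|g\|_{Z^\sigma}\|h\|_{H^\tau},\qquad 0\le\tau\le\sigma+1 .
\end{equation}
Thus $Z^\sigma$ is an algebra. By the chain rule and induction on $\lceil\sigma\rceil$, composition with a smooth function is bounded and Lipschitz on bounded subsets of $Z^\sigma$.

\begin{prop}\label{p:Hs}
Let $\sigma\ge0$, and let $\Xi_j=(G_j,S_j,\zeta_j)$, $\zeta_j\in\Omega_j$, be triples over $r\in\Sch$. Suppose that $\|r\|_{H^\sigma}\le\eta$ and $|\zeta_j-z_j|\le\eta^{\nu_j}$, where $\eta>0$ is small. Then there is $\widehat Q\in\Mz$ such that
\[
\|\cF(\bXi)-\widehat Q\|_{H^{\sigma+1}}\lesssim_\sigma\eta,\qquad\|\cG(\bXi)\|_{Z^\sigma}\lesssim_\sigma1 .
\]
In particular, $\|\cG(\bXi)r+\cF(\bXi)-\widehat Q\|_{H^\sigma}\lesssim_\sigma\eta$.
\end{prop}

\begin{proof}
Fix $j$, drop the index, and let $\Xi_*$ be given by Proposition \ref{p:inv}. We claim that
\begin{equation}\label{claim}
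\|G-G_*\|_{Z^\tau}+\|S-S_*\|_{H^{\tau+1}}\lesssim\eta\qquad\text{for }0\le\tau\le\sigma .
\end{equation}
Subtracting the two equations \eqref{Tc} gives $\|(S-S_*)'\|_{L^2}\lesssim\eta$. Subtracting the two equations \eqref{Tb} then gives $\|(G-G_*)'\|_{L^2}\lesssim\eta$. This is the case $\tau=0$.

Each of $G'$ and $S'$ is a linear combination of $S,\bar S,r,\bar r$ whose coefficients are smooth functions of $\Xi$. Suppose that \eqref{claim} holds for some $\tau$. By \eqref{prod} and the composition bound, $(G-G_*)'$ and $(S-S_*)'$ are $O(\eta)$ in $H^{\min(\tau+1,\sigma)}$. So \eqref{claim} follows in finitely many steps.

Now take $\widehat Q=\cF(\bXi_*)$, and apply \eqref{Fform}, \eqref{prod}, and the composition bound once more.
\end{proof}

We will also need to know that all Sobolev distances are comparable on $\Mz$.

\begin{lem}\label{l:bern}
If $Q_1,Q_2\in\Mz$ and $\sigma\ge0$, then $\|Q_1-Q_2\|_{H^\sigma}\lesssim_\sigma\|Q_1-Q_2\|_{L^2}$.
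\end{lem}

\begin{proof}
For $Q\in\Mz$, let $v(x)$ be the real vector formed from the coefficients of $D_Q$. It ranges over a fixed bounded set. Since $|A_N|^2=\prod_j|z_j|^{-2}$, formula \eqref{formula} expresses $Q$ as a polynomial in $v$. Then \eqref{inter} with $r=0$ is an autonomous polynomial equation for $v$. So $\partial_x^nQ=p_n(v)$ for fixed polynomials $p_n$.

By Hilbert's basis theorem, the ideal generated by all the polynomials $p_n(v_1)-p_n(v_2)$ is generated by those with $n\le n_0$, for some $n_0$. Therefore $u=Q_1-Q_2$ satisfies the pointwise bounds $|\partial_x^nu|\lesssim_n\sum_{l\le n_0}|\partial_x^lu|$. For $n>n_0$ we obtain
\[
\|u\|_{H^n}\lesssim_n\|u\|_{H^{n_0}}\lesssim\|u\|_{H^n}^{n_0/n}\|u\|_{L^2}^{1-n_0/n},
\]
and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

We begin with Schwartz data.

\begin{prop}[Schwartz stability]\label{p:schwartz}
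Let $f\in\Sch$, $Q\in\Mz$, and $\|f-Q\|_{H^s}\le\delta$, where $\delta>0$ is small. Let $q(t)$ be the solution with data $f$, and let $\zeta_j$ be the zeros in Proposition \ref{p:zeros}. Then $r(t)=\mathbf B_{\zeta_N}\cdots\mathbf B_{\zeta_1}q(t)$ is a Schwartz solution of \eqref{dnls}, and
\[
\sup_{t\in\R}\|r(t)\|_{H^s}+\sup_{t\in\R}\dist_{H^s}(q(t),\Mz)\lesssim\delta^\alpha .
\]
\end{prop}

\begin{proof}
The zeros do not depend on $t$, by Lemma \ref{l:det}(iv). Applying Lemma \ref{l:back} $N$ times shows that $r(t)$ is a solution. By Proposition \ref{p:zeros},
\begin{equation}\label{zetas}
|\zeta_j-z_j|\le(C\delta^\alpha)^{\nu_j}.
\end{equation}

We first prove that $\|r(0)\|_{H^s}\lesssim\delta^\alpha$. Suppose that $\|r(0)\|_{H^\sigma}\lesssim\delta^\alpha$ for some $\sigma\in[0,s]$. Proposition \ref{p:zeros} provides this for $\sigma=0$. Write $f=\cG r(0)+\cF$ as in Lemma \ref{l:remove}. Proposition \ref{p:Hs} gives $\widehat Q\in\Mz$ with
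\[
\|\cF-\widehat Q\|_{H^{\sigma+1}}+\|f-\widehat Q\|_{L^2}\lesssim\delta^\alpha,\qquad\|\cG\|_{Z^\sigma}\lesssim1 .
\]
Hence $\|Q-\widehat Q\|_{L^2}\lesssim\delta^\alpha$, and Lemma \ref{l:bern} upgrades this to $\|Q-\widehat Q\|_{H^s}\lesssim\delta^\alpha$. Now
\[
r(0)=\bar\cG\bigl[(f-Q)+(Q-\widehat Q)+(\widehat Q-\cF)\bigr],
\]
so \eqref{prod} gives $\|r(0)\|_{H^{\min(\sigma+1,s)}}\lesssim\delta^\alpha$. After finitely many steps we reach $H^s$.

By \eqref{linear}, $\|r(t)\|_{H^s}\lesssim\delta^\alpha$ for all $t$. We apply Lemma \ref{l:remove} to $q(t)$, and then Proposition \ref{p:Hs} together with \eqref{zetas}. This gives $\dist_{H^s}(q(t),\Mz)\lesssim\delta^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $Q\in\Mz$ satisfy $\|q(0)-Q\|_{H^s}<\delta$. Choose $f_n\in\Sch$ with $f_n\to q(0)$ in $H^s$ and $\|f_n-Q\|_{H^s}\le\delta$. Let $q_n$ be the solution with data $f_n$. Proposition \ref{p:schwartz} gives $\dist_{H^s}(q_n(t),\Mz)\le C\delta^\alpha$, with $C$ independent of $n$ and $t$. For each fixed $t$, Proposition \ref{p:wp} gives $q_n(t)\to q(t)$ in $H^s$. So the same bound holds for $q(t)$.
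\end{proof}

\section{Proof of Theorem \ref{t:sharp}}\label{s:sharp}

We may assume that $s\ge1$ and $z_1=-\rho<0$. Throughout this section $\eps=\delta^{1/2}$.

\subsection{Bifurcation of the embedded eigenvalue}
The next lemma is a version of the Evans function calculation in \cite{KPR}.

\begin{lem}\label{l:split}
For small $\delta>0$ there are $Q\in\Mz$ and $f\in\Sch$ with $\|f-Q\|_{H^s}\lesssim\delta$, such that the zeros of $a(\cdot;f)$ satisfy
\[
|\zeta_1+\rho|\sim\pi-\arg\zeta_1\sim\eps,\qquad|\zeta_j-z_j|\lesssim\delta\quad(j\ge2).
\]
\end{lem}

\begin{proof}
Let $Q$ have phases $\gamma_j=0$ and positions $y_1=0$, $y_j=1/\delta$ for $j\ge2$. Write $D_Q=[A,B]=E_jD_{\Xi_j}$. The coefficients of $E_j$ are bounded.

Suppose $z_j<0$. At $k=z_j$, the determinant of $E_j$ is a nonzero constant, and all entries of $D_{\Xi_j}$ have modulus comparable to $\langle x-y_j\rangle^{-1}$. Therefore
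\begin{equation}\label{Dsize}
|D_Q(x,\sqrt{z_j})|\sim\langle x-y_j\rangle^{-1}.
\end{equation}
At $k=-\rho$ we have $|A|^2-\rho|B|^2=P(-\rho)=0$. So \eqref{Dsize} gives $|A(x,-\rho)|\sim|B(x,-\rho)|\sim1$ for $|x|\le1$. Fix a nonzero $\beta\in C_c^\infty(-1,1)$ with $\beta\ge0$, and put
\[
h(x)=i\beta(x)A(x,-\rho)B(x,-\rho).
\]
Then $\|h\|_{H^s}\lesssim1$.

Let $k$ range over a disc centered at $-\rho$, with $\lambda$ near $i\sqrt\rho$. Let $u$ and $v$ be the columns of $D_Q\,\mathrm{diag}(e^{-ikx},e^{ikx})$. Let $\tilde u$ solve \eqref{KN} with potential $Q+\delta h$, with $\tilde u=u$ for $x\le-1$. The function $W(k)=\det(\tilde u,v)|_{x=1}$ is holomorphic in the disc. We have
\[
\det(\tilde u,v)'=\delta\lambda\,(\bar h\tilde u_1v_1+h\tilde u_2v_2),\qquad \tilde u=u+O(\delta)\ \text{ on }[-1,1].
\]
Integrating over $[-1,1]$ gives
\begin{align*}
W(k)&=P(k)+\delta k\int\bigl(\bar hAB-hA^\#B^\#\bigr)dx+O(\delta^2)\\
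&=b(k+\rho)^2+i\ell\delta+O\bigl(|k+\rho|^3+\delta|k+\rho|+\delta^2\bigr).
\end{align*}
Here $b=\rho^{-2}\prod_{j\ge2}|1+\rho/z_j|^2>0$ and $\ell=2\rho\int\beta\,|AB|^2(x,-\rho)\,dx\sim1$. By Rouch\'e's theorem, $W$ has a zero
\[
k_\delta=-\rho+e^{3\pi i/4}(\ell\delta/b)^{1/2}+O(\delta)\in\C^+ .
\]
At this zero, $\tilde u$ is a multiple of $v$ for $x\ge1$, so it decays exponentially at both ends. Hence $a(k_\delta;Q+\delta h)=0$.

By Lemma \ref{l:det}(i), (ii) and Hurwitz's theorem, we can choose $f\in\Sch$ with $\|f-Q-\delta h\|_{H^s}\le\delta^2$ such that $a(\cdot;f)$ has a zero within $\delta$ of $k_\delta$. This zero is $\zeta_1$, and it has the stated properties.

Let $j\ge2$. If $z_j\in\C^+$, then Proposition \ref{p:zeros} gives the required bound. If $z_j<0$, then \eqref{Dsize} gives $|D_Q(x,\sqrt{\zeta_j})|\lesssim|\zeta_j-z_j|+\delta$ on the support of $h$. Lemma \ref{l:loc} then yields
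\[
|\zeta_j-z_j|^2\lesssim\delta|\zeta_j-z_j|+\delta^2 ,
\]
so $|\zeta_j-z_j|\lesssim\delta$.
\end{proof}

Let $q(t)$ be the solution with data $f$, and let $r(t)$ be as in Proposition \ref{p:schwartz}. That proposition and \eqref{massr} give
\begin{equation}\label{rsize}
M(r(t))\sim\eps,\qquad\|r(t)\|_{H^1}^2\lesssim\eps\qquad\text{for all }t .
\end{equation}

\subsection{Dispersion of the remainder}
We use an interaction Morawetz functional of the type developed in \cite{PV,IT}.

\begin{lem}\label{l:disp}
There is $t_*\ge0$ such that $\|r(t_*)\|_{L^\infty}\lesssim\eps^2$.
\end{lem}

\begin{proof}
We first show that $r$ is concentrated near the frequency $2\rho$. Put
\[
\mathcal K=\cH_2-4\rho\cH_1+4\rho^2M,\qquad\Phi(z)=8z^2+32\rho z+16\rho^2\log z .
\]
By \eqref{shift} and \eqref{values},
\[
\mathcal K(r)=\mathcal K(f)-\mathcal K(Q)-\sum_j\im\bigl(\Phi(\zeta_j)-\Phi(z_j)\bigr).
\]
Since $d\Phi/dz=16(z+\rho)^2/z$, Lemma \ref{l:split} gives $|\mathcal K(r)|\lesssim\delta=\eps^2$. The quadratic part of $\mathcal K(r)$ is $\|r'-2i\rho r\|_{L^2}^2$, and the other terms are $O(\eps^2)$ by \eqref{rsize}. Since $\mathcal K$ is conserved,
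\begin{equation}\label{freq}
\|r'(t)-2i\rho r(t)\|_{L^2}\lesssim\eps\qquad\text{for all }t .
\end{equation}

Set $m=|r|^2$, $p=\im(\bar rr')$, and $n=p+\frac12m^2$. Equation \eqref{dnls} gives the local conservation laws
\[
m_t+\bigl(2p+\tfrac32m^2\bigr)'=0,\qquad n_t+\bigl(2|r'|^2+3mp+m^3-\tfrac12m''\bigr)'=0 .
\]
Define
\[
I(t)=\iint_{x<y}\bigl(m(x)n(y)-n(x)m(y)\bigr)\,dx\,dy .
\]
By \eqref{rsize}, $I$ is bounded in $t$. Using $m|r'|^2=\frac14(m')^2+p^2$, we compute
\begin{align*}
\frac{dI}{dt}&=2\int m\bigl(2|r'|^2+3mp+m^3-\tfrac12m''\bigr)-n\bigl(2p+\tfrac32m^2\bigr)\,dx\\
&=\int2(m')^2+m^2p+\tfrac12m^4\,dx .
\end{align*}

Put $Y(t)=\int(m')^2+m^3\,dx$. Then $\|m\|_{L^\infty}^{5/2}\lesssim\int m^{3/2}|m'|\,dx\le Y$. We also have $|p-2\rho m|\le m^{1/2}|r'-2i\rho r|$. So \eqref{freq} gives
\[
\int m^2|p-2\rho m|\,dx\lesssim\eps\,\|m\|_{L^\infty}\Bigl(\int m^3\,dx\Bigr)^{1/2}\lesssim\eps Y^{9/10}.
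\]
Therefore
\[
\frac{dI}{dt}\ge cY-C\eps Y^{9/10}.
\]
Suppose that $Y(t)\ge C_1\eps^{10}$ for all $t\ge0$, where $C_1$ is a large constant. Then $dI/dt\gtrsim\eps^{10}$ for all $t\geq0$, which contradicts the boundedness of $I$. So $Y(t_*)\lesssim\eps^{10}$ for some $t_*\ge0$, and $\|r(t_*)\|_{L^\infty}^2\lesssim Y(t_*)^{2/5}\lesssim\eps^4$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
We work at time $t_*$ and write $q=q(t_*)$, $r=r(t_*)$. Let $\Xi_j=(e^{i\theta_j},S_j,\zeta_j)$ be the triples given by Lemma \ref{l:remove}. Put $\varphi_j=\arg\zeta_j$ and $v_j=\varphi_j-|\theta_j|\geq0$. By \eqref{Ta},
\[
v_j^2\lesssim|S_j|^2\lesssim v_j .
\]
So \eqref{mono0} and Lemma \ref{l:disp} give $\theta_j'\ge cv_j^2-C\eps^4$.

In particular $\theta_j'>0$ wherever $\theta_j=0$, so $\theta_j$ has a single zero $x_j$. To the right of $x_j$ we have $v_j'\le-cv_j^2+C\eps^4$. To the left, the same holds with $x$ reversed. By comparison,
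\begin{equation}\label{vj}
v_j(x)\lesssim\eps^2+|x-x_j|^{-1}.
\end{equation}

Let $\z'\in\prod_j\overline{\Omega_j}$, and let $\widetilde Q\in\mathcal M_{\z'}$ have positions $\tilde y_j$. Let $E$ be the union of the $2N$ intervals of radius $\eps^{-2}$ centered at the points $x_j$ and $\tilde y_j$. By \eqref{decay} and Lemma \ref{l:disp},
\begin{equation}\label{E}
\int_{\R\setminus E}|\widetilde Q|^2\,dx+\int_E|r|^2\,dx\lesssim\eps^2 .
\end{equation}

The set $\R\setminus E$ has at most $2N+1$ components. On such a component $J$, each $\theta_j$ has a constant sign, and \eqref{vj} gives
\[
|G_j-e^{\pm i\varphi_j}|+|S_j|^2\lesssim\eps^2
\]
with that sign. Recall that $\cG$ is smooth and even in $(S_1,\dots,S_N)$. Hence the unimodular function $\cG(\bXi(x))$ stays within $O(\eps^2)$ of a constant on $J$. The last identity in \eqref{removed} then shows that
\[
\Bigl|\int_J\bigl(|q|^2-|r|^2\bigr)\,dx\Bigr|\lesssim\eps^2 .
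\]
Summing over $J$ and using \eqref{E} and \eqref{rsize}, we find
\[
\int_{\R\setminus E}|q|^2\,dx\ge M(r)-C\eps^2\gtrsim\eps .
\]
Another use of \eqref{E} gives
\[
\|q-\widetilde Q\|_{L^2}\ge\|q\|_{L^2(\R\setminus E)}-C\eps\gtrsim\eps^{1/2}=\delta^{1/4},
\]
uniformly in $\z'$ and $\widetilde Q$. On the other hand, $\dist_{H^s}(q(0),\Mz)\lesssim\delta$ by Lemma \ref{l:split}. Replacing $\delta$ by a small constant multiple of itself completes the proof.
\end{proof}

\end{document}
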